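\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Eis}{Eis}
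\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\br}{br}

\begin{document}
\title[On Beilinson's conjecture for $\SO(n,2)\times\GL_2$]{On Beilinson's conjecture for orthogonal and Hermitian cusp forms twisted by an elliptic cusp form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-CAP holomorphic cuspidal eigenform on $\SO(n,2)$, $n\geq 3$, of any level and any cohomological weight, and let $h$ be an elliptic newform of larger weight. We study $L(s,G\times h)$ at the non-critical points where Beilinson's regulator has rank one, the near-central point excepted. From a Klingen Eisenstein series on $\SO(n+1,2)$ we construct an extension of Nori motives, and we prove that the $L$-value is its regulator times the period which Beilinson's conjecture predicts. No non-vanishing hypothesis and no auxiliary period occur. It follows that these values are periods in the sense of Kontsevich and Zagier. For $n=4$ the result applies to the degree $12$ $L$-function of a Hermitian cusp form of degree two twisted by $h$. The proof is unconditional, except at no more than $n/2$ points close to the centre, where it uses Arthur's transfer to general linear groups.
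\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The $L$-function of degree six which Gritsenko \cite{Gr} attached to a Hermitian cuspidal eigenform $G$ of degree two is, up to a shift and elementary Euler factors, the standard $L$-function of a holomorphic form on $\SO(4,2)$. Its twist by an elliptic newform $h$ therefore belongs to the family of tensor product $L$-functions $L(s,G\times h)$ on $\SO(n,2)\times\GL_2$. The members with $n=1,2,3$ are the Rankin--Selberg convolution, the triple product and the twisted spinor $L$-function. Algebraicity of critical values was obtained for $n=3$ by Furusawa \cite{Fu} and by B\"ocherer and Heim \cite{BH}, and for definite orthogonal groups by Furusawa and Morimoto \cite{FM}. Bouganis and Psyroukis \cite{BP} raised the question of the arithmetic nature of the special values when $n=4$. They studied a Hermitian analogue of an integral of Heim, and related it to the degree $12$ Euler factor at the inert primes.

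Only finitely many points are critical. At the other integers, Beilinson \cite{Be} predicts that the value is a period times a determinant of regulators of extensions of motives. The size of this determinant, which we call the rank, is the order of the trivial zero at the reflected point. Beilinson proved such a formula for $n=1$ in weight two. Later results, such as those of Kings \cite{Ki} for Hilbert modular surfaces and of Lemma \cite{Le} for Siegel threefolds, push forward Eisenstein classes from modular curves. That construction is tied to Shimura varieties of small dimension, and we know of no earlier regulator formula for $L(s,G\times h)$ with $n\geq4$ and $G$ general.

In this paper we treat the rank one points for every $n\geq3$. To describe the result, suppose that $G$ has scalar weight $k\geq n$ and is not CAP, and that $h$ has weight $\ell>k$. In the unitary normalisation, the rank one points to the right of the centre are
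\[
m=j-\tfrac12(n+\ell-1),\qquad \max(k+1,\ \ell+n-k)\leq j\leq \ell .
\]
Let $M$ be the motive which $G$ generates in the cohomology of its Shimura variety, let $M(h)$ be the motive of $h$, and put $r=\lfloor n/2\rfloor+1$. In Theorem \ref{main} we construct an extension $\cX$ of $M(h)^\vee(-j)$ by $M$ such that
\[
L^S(m,G\times h)=\pi^{2mr}\left(\pi^{\ell-1}\langle h,h\rangle\right)^{r-1}\Reg(\cX).
\]
The levels, the character of $h$ and the quadratic space are arbitrary, and vector weights are allowed. The theorem is unconditional for $m\geq n/2+1$. This covers all the points above unless $2k-2n+2\leq\ell\leq 2k$. For $1<m<n/2+1$ we use the weak transfer to general linear groups. When $M$ has the expected realisations, the formula is exactly the one conjectured by Beilinson (Corollary \ref{beil}). In any case it shows that the $L$-value is a period (Corollary \ref{periods}). The Hermitian case is Corollary \ref{herm}.

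The extension comes from restricting an Eisenstein class on a Shimura variety for $\SO(n+1,2)$ to a divisor. Building mixed motives from Eisenstein cohomology is an idea of Harder \cite{Hd}. The use of relative cohomology along a divisor is due to Sangiovanni Vincentelli and Skinner \cite{SS}, who applied it to $\SO(2,2)\subset\SO(3,2)$ to construct an Euler system; see also \cite{HKM}. The regulator turns out to be an integral of Ginzburg, Piatetski-Shapiro and Rallis \cite{GPSR}, which for $n=3$ is Furusawa's. Its normalising factor is evaluated by the induction of \cite{FM}. The main new step is an explicit primitive of the Eisenstein form, valid for all $n$ and all weights. It turns the archimedean zeta integral into the integral of a Hodge norm, which cannot vanish.

Let us also say what is not proved. We work with extensions of mixed motives, as in Scholl's formulation \cite{Sc} of the conjecture, and up to algebraic factors. We do not lift the extensions to $K$-theory, discuss their integrality, or bound the dimension of the $\mathrm{Ext}$ group. For the equal weights $\ell=k$ considered in \cite{BP} the rank jumps from zero to two, and our method does not reach rank two.

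\begin{notation}
We regard $\Qb$ as a subfield of $\C$, and write $a\sim b$ if $a\in\Qb^\times b$. We put $\e(z)=e^{2\pi iz}$ and let $\psi$ be the character of $\A/\Q$ with $\psi_\infty=\e$. Quadratic forms are denoted by $q$, with $(x,y)=q(x+y)-q(x)-q(y)$. The letter $S$ denotes a sufficiently large finite set of primes. Measures on finite adelic groups give rational volume to open compact subgroups. Throughout, $h$ is a newform of weight $\ell$, with unitary automorphic representation $\tau$, and
\[
Q(h):=\pi^{\ell-1}\langle h,h\rangle,\qquad \langle h,h\rangle=\int |h|^2y^{\ell-2}\,dx\,dy .
\]
\end{notation}

\section{Preliminaries}

Let $W$ be a rational quadratic space of signature $(d,2)$ with $d\geq3$. It is isotropic, so $W=\Q e\oplus W_1\oplus\Q f$ for a hyperbolic pair $e,f$. The unipotent radical $U$ of the stabiliser of $\Q e$ consists of the maps
\[
u(x):\quad e\mapsto e,\qquad y\mapsto y-(x,y)e,\qquad f\mapsto f+x-q(x)e\qquad(x,y\in W_1).
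\]

\begin{defn}
We put $\mathcal D_W=\{[Z]\in\mathbb P(W_\C)\mid q(Z)=0,\ (Z,\overline Z)<0\}$. For a neat level $K$, the Shimura variety of $W$ is the canonical model over $\Q$ of
\[
Y=\SO(W)(\Q)\backslash\, \mathcal D_W\times\SO(W)(\A_f)/K .
\]
\end{defn}

The points of $\mathcal D_W$ are $Z=u(z)f$, with $z=x+iy\in W_{1,\C}$ and $q(y)<0$. The canonical bundle is the $d$-th power of the tautological one. We write $dZ$ for the $d$-form corresponding to $Z^{\otimes d}$, normalised so that $dZ=dz$ when $Z=u(z)f$.

Let $E_\Lambda$ be the irreducible representation of $\SO(W)$ of highest weight $\Lambda=(\Lambda_1,\Lambda_2,\dots)$. It is defined over $\Qb$, and we call its $\Qb$-rational vectors algebraic. Its restriction to the group of a non-degenerate hyperplane is multiplicity free. It contains $E_\nu$ exactly when $\Lambda_1\geq\nu_1\geq\Lambda_2\geq\cdots$, where the last entry for the even orthogonal group is replaced by its absolute value.

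Giving $Z$ the type $(1,-1)$ makes $E_\Lambda$ a variation of Hodge structure of weight $0$ on $Y$. The form $(x,\overline y)$ induces an $\SO(W)(\R)$-invariant Hermitian form $\langle\ ,\ \rangle$ on $E_\Lambda$, which is definite on each Hodge component. The last step of the Hodge filtration is $F^{\Lambda_1}=u(z)E_\Lambda^f$. Here $E_\Lambda^f$ is the space fixed by the unipotent radical of the stabiliser of $\Q f$. It is irreducible of highest weight $(\Lambda_2,\Lambda_3,\dots)$ under $\SO(W_1)$.

\begin{defn}
A modular form of weight $\Lambda$ is a holomorphic $d$-form $G$ on $Y$ with values in $F^{\Lambda_1}$. It has a Fourier expansion
\[
G(z,g)=(2\pi i)^{d+\Lambda_1}\sum_{T\in W_1}\e((T,z))\,u(z)\,a(T,g)\,dz,\qquad a(T,g)\in E^f_\Lambda .
\]
We call $G$ \emph{arithmetic} if all $a(T,g)$ are algebraic, and a \emph{cusp form} if only $T$ with $q(T)<0$ occur.
\end{defn}

Classical forms of scalar weight $k\geq d$ correspond to $\Lambda=(k-d,0,\dots,0)$. We will use the following standard facts.

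\begin{proposition}\label{facts}
\leavevmode
\begin{itemize}
\item[(a)] The group $H^i(Y,E_\Lambda)$ has weights at least $i$. Its filtrations $F$ and $\Fb$ jump only at the numbers $\frac d2\pm(\Lambda_a+\frac d2+1-a)$. The two largest of these are $d+\Lambda_1$ and $d-1+\Lambda_2$. The two smallest are $-\Lambda_1$ and $1-\Lambda_2$.
\item[(b)] The spaces $F^{d+\Lambda_1}H^d(Y,E_\Lambda)$ and $F^{d+\Lambda_1}H_c^d(Y,E_\Lambda)$ are those of modular forms and of cusp forms. A form is arithmetic if and only if it lies in algebraic de Rham cohomology over $\Qb$.
\item[(c)] The smooth $E_\Lambda$-valued forms whose derivatives all have moderate growth compute $H^*(Y,E_\Lambda)$. The filtrations by total Hodge type induce $F$ and $\Fb$, and the differential is strict for both.
\end{itemize}
\end{proposition}
\begin{proof}
For (a) and the first part of (b), see \cite{Fa} and \cite{HZ}. The rest of (b) is the $q$-expansion principle of \cite{H2}. Part (c) follows from the logarithmic Dolbeault lemma of \cite{H3} and the degeneration of the Hodge spectral sequence; see also \cite{HZ}.
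\end{proof}

If $W_0$ is positive definite, a form of weight $\mu$ on $\SO(W_0)$ is a smooth $\SO(W_0)(\Q)$-equivariant function $\phi:\SO(W_0)(\A_f)\to E_\mu$. The space of these is a direct sum of irreducible representations, each spanned by forms with algebraic values. By an automorphic representation of weight $\mu$ we mean such a summand.

\section{Motives and $L$-functions}

\subsection{Motives}
A motive is a Nori motive over $\Q$ with coefficients in $\Qb$ \cite{HM}. Its Betti and de Rham realisations are $\Qb$-spaces with the same complexification. The involution $F_\infty$ is extended $\C$-linearly, and exchanges $F$ and $\Fb$. Pure motives are semisimple. We use the six operations on Nori motivic sheaves and their compatibility with the realisations \cite{IM,Te,Tu}.

A motive over the base field $\Qb$ is \emph{of abelian type} if it lies in the Tannakian category generated by abelian varieties. The Hodge realisation is fully faithful on such motives, by Andr\'e's theorem \cite{An} and the comparison of his category with Nori's \cite[Chapter 10]{HM}.

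\begin{lemma}\label{rigid}
Let $\mathcal F,\mathcal F'$ be motivic local systems on a smooth variety $Y$ over $\Q$, with fibres of abelian type. A morphism of their variations of Hodge structure, whose \'etale realisation is defined over $\Q$, is motivic.
\end{lemma}
\begin{proof}
Over $\Qb$, the motive $H^0(Y,\mathcal Hom(\mathcal F,\mathcal F'))$ embeds in a finite sum of fibres, so it is of abelian type. The morphism is a Hodge class in it, hence is motivic over $\Qb$. Being Galois invariant, it descends to $\Q$.
\end{proof}

On the finite \'etale cover of the Shimura variety attached to $\mathrm{GSpin}(W)$, the variation $W$ is a direct summand of the endomorphisms of the first homology of the Kuga--Satake abelian scheme. We apply Lemma \ref{rigid} to the projectors, the descent data and the Hecke correspondences. It follows that every $E_\Lambda$ is a motivic local system, and that $H^i(Y,E_\Lambda)$ and $H^i_c(Y,E_\Lambda)$ are motives on which the Hecke operators act.

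Let $M(h)$ be the simple motive in the cohomology of the modular curve with $L$-function $L(s-\frac{\ell-1}{2},\tau)$. Let $\gamma,\gamma'$ be a de Rham basis of a Tate twist of $M(h)^\vee$, with $\gamma$ in the last step of the Hodge filtration. Computing the cup product of $\gamma$ and $F_\infty\gamma$ gives the familiar relation
\begin{equation}\label{Qh}
F_\infty\gamma\in\Qb^\times Q(h)\gamma'+\C\gamma .
\end{equation}

\subsection{$L$-functions}
An unramified representation of a $p$-adic special orthogonal group has a Satake parameter $t_p$, which we view in the standard representation of the $L$-group.

\begin{defn}
For an eigenform or automorphic representation $\Pi$ on a special orthogonal group, we put
\[
L^S(s,\Pi\times h):=\prod_{p\notin S}\det\left(1-t_p(\Pi)\otimes t_p(\tau)\,p^{-s}\right)^{-1}.
\]
\end{defn}

The \emph{exponents} of $t_p$ are the numbers $\log_p|\alpha|$, where $\alpha$ runs over its eigenvalues. Those of $t_p(\tau)$ are zero, by Deligne's theorem. A unitary representation has a bounded spherical function. So by \cite{Ma}, for such a representation of the group of a space of dimension $d+2$,
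\begin{equation}\label{bound}
\text{each exponent is at most } d/2,\text{ and for } d\geq 2 \text{ the sum of any two is at most } d-1 .
\end{equation}
For the few points close to the centre we will need more than this.

\medskip\noindent
\textbf{(WT)} \emph{Every discrete automorphic representation of a special orthogonal group over $\Q$ has the same infinitesimal character, and almost everywhere the same Satake parameters, as an isobaric sum of blocks
\[
\tau'|\det|^{(b-1)/2}\boxplus\tau'|\det|^{(b-3)/2}\boxplus\dots\boxplus\tau'|\det|^{(1-b)/2},
\]
with each $\tau'$ unitary and cuspidal.}

\medskip\noindent
This is Arthur's weak transfer \cite{Ar}, in the form given by Shin \cite{Sh}. The proof there is conditional on the weighted fundamental lemma, so we keep track of its use.

Let $\varrho_d$ denote $\wedge^2$ if $d$ is even and $\Sym^2$ if $d$ is odd. For an integer $c\equiv \ell-d\pmod 2$ with $3\leq c\leq\ell-1$, we have
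\begin{equation}\label{sturm}
L^S(c,\tau,\varrho_d)\sim\begin{cases}\pi^c&d\text{ even},\\ \pi^{2c}Q(h)&d\text{ odd}.\end{cases}
\end{equation}
The first case is a critical Dirichlet $L$-value, and the second is Sturm's theorem \cite{St}.

\subsection{The regulator}\label{regsec}
Let $V$ have signature $(n,2)$ with $n\geq3$, and let $X$ be its Shimura variety. Let $G$ be a cusp form of weight $\nu$ which is an eigenform at almost all primes. We put
\[
k:=n+\nu_1,\qquad r:=\lfloor n/2\rfloor+1 .
\]
We assume that $G$ is \emph{not CAP}: its eigenvalues are not those of a representation induced from an automorphic representation of a proper Levi subgroup. They then do not occur in the boundary cohomology. So their generalised eigenspace is the same in $H^n_c(X,E_\nu)$ and in $H^n(X,E_\nu)$, and is pure of weight $n$. Replacing $G$ by a form with the same eigenvalues, we may assume that $G\in F^kM_{\dR}$ for a simple submotive $M$ of this eigenspace.

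For an $n$-form $\alpha$ of moderate growth we put $\langle\alpha,G\rangle=\int_X\alpha\wedge\overline G$, the values being contracted by the Hermitian form. Let $\overline M$ be obtained from $M$ by conjugating the coefficients. Poincar\'e duality gives a morphism $H^n(X,E_\nu)\to\overline M^\vee(-n)$. Its restriction to $M$ is an isomorphism, since $\langle G,G\rangle\neq0$. We thus obtain a motivic projection
\[
\pr_M:H^n(X,E_\nu)\longrightarrow M,\qquad\langle\pr_M\alpha,G\rangle=\langle\alpha,G\rangle .
\]
We consider the integers $j$ with
\begin{equation}\label{range}
\max(k+1,\ \ell+n-k)\leq j\leq\ell-\nu_2 .
\end{equation}
They exist exactly when $\ell>k+\nu_2$. We put
\begin{equation}\label{AB}
A:=j-n-1,\qquad B:=\ell-j,\qquad m:=j-\frac{n+\ell-1}2=\frac{A-B}2+1 .
\end{equation}
Then \eqref{range} says that $A\geq\nu_1\geq B\geq\nu_2$. The motive $M':=M(h)^\vee(-j)$ has Hodge types $(j,1-B)$ and $(1-B,j)$. We fix a generator $\gamma$ of $F^jM'_{\dR}$.

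\begin{defn}
Given an extension $0\to M\to\cX\to M'\to0$, choose lifts $\gamma_1\in F^j\cX_\C$ and $\gamma_2\in\Fb^{1-B}\cX_\C$ of $\gamma$. We define
\[
\Reg(\cX):=(2\pi i)^{-n}\langle\gamma_1-\gamma_2,G\rangle .
\]
\end{defn}

This does not depend on the lifts, because $F^jM=0$ and $\Fb^{1-B}M$ is orthogonal to $G$. It is a $\Qb$-linear function on $\mathrm{Ext}^1(M',M)$.

To compare with Beilinson's conjecture, we say that $M$ is \emph{a motive for $G$} if it has the realisations expected when $G$ is stable:
\begin{itemize}
\item $M$ has rank $2r$, and its Hodge degrees are $\frac n2\pm(\nu_a+\frac n2+1-a)$ for $1\leq a\leq r$;
\item $M^\vee\cong M(n)$, and $F_\infty$ has trace zero;
\item $L^S(M,s+\frac n2)$ is the standard $L$-function of $G$.
\end{itemize}
This notion is used only to interpret our formula. Put $\cN=M\otimes M'^{\vee}$, so that $L^S(\cN,0)=L^S(m,G\times h)$. The \emph{rank} at $j$ is the dimension of the cokernel of
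\[
\cN_B^+\otimes\C\longrightarrow(\cN_{\dR}/F^0)\otimes\C .
\]
We may view $\cX$ as an extension of the unit motive by $\cN$. Its class in the cokernel is $\rho=1_F-1_+$, where $1_F$ is a lift of $1$ to $F^0$ and $1_+$ is a lift fixed by $F_\infty$. In rank one, let $\det(\cX)$ be the determinant of a basis of $\cN_B^+$ together with $\rho$, computed in a basis of $\cN_{\dR}/F^0$. For $m>1$, the weak form of Beilinson's conjecture \cite{Be,Sc} asserts that
\begin{equation}\label{conj}
L^S(\cN,0)\sim\det(\cX)\quad\text{for some extension }\cX .
\end{equation}

\begin{proposition}\label{prediction}
Suppose that $M$ is a motive for $G$ and $\ell>k+\nu_2$. The integers $j>(n+\ell)/2$ of rank one are exactly those in \eqref{range}. For these,
\[
\det(\cX)\sim\pi^{2mr}Q(h)^{r-1}\Reg(\cX).
\]
\end{proposition}
\begin{proof}
We have $\dim\cN_B^+=2r$, so the rank is $2r-\dim F^0\cN$. Also $\dim F^0\cN=\dim F^jM+\dim F^{j-\ell+1}M$. The list of Hodge degrees shows that this equals $2r-1$ exactly in the range \eqref{range}.

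Let $\gamma^\perp$ be a non-zero element of $M'^\vee_{\dR}$ which annihilates $\gamma$. Then $F^0\cN=F^{1-\nu_1}M\otimes\gamma^\perp$, and $F^{1-\nu_1}M$ is a hyperplane in $M$. It is the kernel of
\[
\lambda(y)=(2\pi i)^{-n}\langle F_\infty y,G\rangle .
\]
This functional is rational on $M_{\dR}$, since up to sign it is the de Rham cup product with the arithmetic class $F_\infty\overline G$. As $\cN_\C=\cN_\C^+\oplus(M_\C\otimes\gamma^\perp)$, we can choose $1_+$ so that $\rho=y\otimes\gamma^\perp$. Then
\[
\det(\cX)\sim\lambda(y)\cdot\det\left(\cN_B^+\to\cN_{\dR}/(M_{\dR}\otimes\gamma^\perp)\right).
\]
We evaluate the identity $1_F-F_\infty1_F=\rho-F_\infty\rho$ at $\gamma$. By \eqref{Qh}, it shows that $\gamma_1-\gamma_2$ is a non-zero algebraic multiple of $Q(h)F_\infty y$. Hence $\lambda(y)\sim\Reg(\cX)/Q(h)$.

The second factor is $\delta(M)(c^+c^-)^r$. Here $\delta$ is the determinant of the period matrix, and $c^\pm$ are the values at $\gamma$ of generators of $(M'^\vee_B)^\pm$. Self-duality gives $\delta(M)\sim\pi^{-nr}$. Equation \eqref{Qh} gives $c^+c^-\sim Q(h)\delta(M'^\vee)\sim\pi^{n+2m}Q(h)$. The Proposition follows.
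\end{proof}

\section{Klingen Eisenstein Series}\label{eissec}

Let $W$ have signature $(d,2)$ with $d\geq 3$, and let $I=\Q e_1\oplus\Q e_2$ be an isotropic plane in it. Its stabiliser $P$ has unipotent radical $N$ and Levi quotient $\GL(I)\times\SO(W_0)$, where $W_0=I^\perp/I$ is positive definite of dimension $d-2$. In this Section, $A$ and $B$ are any integers with
\begin{equation}\label{cond}
A>B\geq0,\qquad A+B+d=\ell,\qquad\text{and either } A-B\geq d-1\text{ or (WT) holds.}
\end{equation}
We again put $m=(A-B)/2+1$. Let $\sigma$ be an automorphic representation of $\SO(W_0)$ of weight $\mu$ with $|\mu_1|\leq B$, and let $\Lambda=(A,B,\mu)$.

For an isotropic plane $\Sigma\subset W_\C$, let $E(\Sigma)\subset E_\Lambda$ be the space fixed by the unipotent radical of its stabiliser. For an isotropic vector $Z$ not orthogonal to $I$, put
\[
\epsilon=(Z,e_1)e_2-(Z,e_2)e_1,\qquad\Sigma_Z=\C Z\oplus\C\epsilon .
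\]
Both $\Sigma_Z^\perp/\Sigma_Z$ and $W_{0,\C}$ are identified with $(I_\C^\perp\cap Z^\perp)/\C\epsilon$. So there is an isomorphism of $P$-equivariant bundles, defined over $\Qb$,
\[
E(\Sigma_Z)\cong\Sym^{A-B}\Sigma_Z\otimes(\wedge^2\Sigma_Z)^{B}\otimes E_\mu .
\]
(If $d$ is even, we choose the sign of the last entry of $\Lambda$ to make this true.) For $p\in\Sym^{A-B}\Sigma_Z$ and $\phi\in E_\mu$, we write $p\cdot\phi$ for $p\otimes(Z\wedge\epsilon)^B\otimes\phi$. We consider the holomorphic forms
\begin{equation}\label{seed}
\omega(Z,g)=(2\pi i)^{d+A}\sum_{c\in\Q}\e\!\left(c\,\frac{(Z,e_2)}{(Z,e_1)}\right)(Z,e_1)^{-\ell}\,Z^{A-B}\cdot b(c,g)\ dZ,
\end{equation}
with $b(c,g)\in E_\mu$. This expression is homogeneous of degree $0$ in $Z$, is invariant under $N(\R)$, and has values in $F^A$. Under $\mathrm{SL}(I)$ it transforms as a form of weight $\ell$. It is homogeneous of degree $-(2m+d-2)$ in $(e_1,e_2)$, while the modulus character of $P$ is $|\det|^{d-1}$.

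\begin{defn}
A \emph{section} is a form \eqref{seed}, invariant under $P(\Q)N(\A)$, whose coordinates lie in the normalised induction of $\tau|\det|^{m-1/2}\otimes\sigma$. It is \emph{arithmetic} if all $b(c,g)$ are algebraic. Its Eisenstein series is
\[
\Eis(\omega):=\sum_{\delta\in P(\Q)\backslash\SO(W)(\Q)}\delta^*\omega .
\]
\end{defn}

Under $\SO(W)(\A_f)$, the sections form the representation induced from $\tau_f|\det|^{m-1/2}\otimes\sigma_f$. The function $b(g):=b(1,g)$ is obtained by applying the Whittaker functional of $\tau_f$. We denote by $\mm$ the system of Hecke eigenvalues of this representation outside $S$.

\begin{lemma}\label{separation}
Suppose that $\mm$ is induced from a twist of a discrete automorphic representation of a Levi subgroup of $\SO(W)$, the whole group being allowed. Then this subgroup is $\GL_2\times\SO(W_0)$, and the $\GL_2$-component is $\tau|\det|^{m-1/2}$ or its dual.
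\end{lemma}
\begin{proof}
Write the Levi subgroup as a product of general linear groups and a group $\SO(W')$.

Suppose first that $A-B\geq d-1$, so that $m-\frac12>\frac{d-1}2$. The exponent $m-\frac12$ occurs twice in $\mm$, so $W'\neq W$ by \eqref{bound}. The exponents coming from $\SO(W')$, and those of $\sigma$, are then at most $\frac d2-1$. Hence the four eigenvalues of exponent $\pm(m-\frac12)$ are those of the general linear factors and their duals. The classification of isobaric representations \cite{JS} gives the claim.

Suppose now that (WT) holds. By \cite{JS}, it is enough to show that $\tau|\det|^{m-1/2}$ does not occur in the transfer from $\SO(W')$. If it did, its block would contain $\tau|\det|^{m-3/2}$. Then $A+\frac d2-1$ would occur in the infinitesimal character $\pm(A+\frac d2,B+\frac d2-1,\dots)$. This is impossible, as $A>B$.
\end{proof}

The series $\Eis(\omega)$ converges absolutely if $A-B\geq d-1$. Otherwise we define it by analytic continuation. A pole at the real point $m-\frac12>0$ would have a square integrable residue \cite{MW} with eigenvalues $\mm$, which Lemma \ref{separation} excludes. Thus $\Eis$ is defined and equivariant on the whole induced representation. It therefore commutes with $\partial$ and $\overline\partial$ and preserves Hodge types. In particular, $\Eis(\omega)$ is a modular form of weight $\Lambda$.

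\begin{proposition}\label{eismot}
The generalised eigenspace $H^d(Y,E_\Lambda)_\mm$ is a direct sum of copies of $M(h)^\vee(-d-A)$. If $\omega$ is arithmetic, then so is $\Eis(\omega)$.
\end{proposition}
\begin{proof}
Let $\jmath$ be the inclusion of $Y$ in its Baily--Borel compactification. Let $C$ be the union of the one-dimensional boundary strata, and $\mathcal R^q$ the restriction of $R^q\jmath_*E_\Lambda$ to $C$. By the theorems of Pink \cite{Pi} and of Burgos and Wildeshaus \cite{BW}, the realisations of $\mathcal R^q$ are those attached to the representation $H^q(\mathrm{Lie}\,N,E_\Lambda)$ of $\GL(I)\times\SO(W_0)$. The stalks at the zero-dimensional strata are given in the same way by the cohomology of $\GL_1\times\SO(W_1)$. These descriptions are Hecke equivariant.

Consider the interior cohomology of $Y$, these stalks, and the non-cuspidal cohomology of $C$. Their eigenvalues are induced from twists of discrete representations of $\SO(W)$, $\GL_1\times\SO(W_1)$ or $\GL_1^2\times\SO(W_0)$. By Lemma \ref{separation}, $\mm$ is not among them. Therefore $H^d(Y,E_\Lambda)_\mm$ embeds in $H^1(C,\mathcal R^{d-1})_\mm$.

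The fibres of $\mathcal R^{d-1}$ are computed from a toroidal compactification of a Kuga family. Over a point of $C$, its strata are torus torsors over abelian varieties; see \cite[Section 8]{Wi}. So the weight graded pieces of $\mathcal R^{d-1}$ have fibres of abelian type. By Lemma \ref{rigid}, they are the usual motivic local systems on the modular curves which make up $C$.

A cuspidal representation $\tau'$ of $\GL(I)$ contributes to their cohomology the motive with $L$-function $L(s-\frac12,\tau'^\vee)$. By Lemma \ref{separation}, and after allowing for the modulus character, the only ones in the $\mm$-part are $\tau|\det|^{m+d/2-1}$ and $\tau^\vee|\det|^{d/2-m}$. The first gives $M(h)^\vee(-d-A)$. The second gives a motive of weight $d-2m+1<d$, which cannot occur in $H^d(Y,E_\Lambda)$. This proves the first claim.

For the second we follow Harris \cite{H1}. The constant term along $N$ of a modular form is the part of its Fourier expansion at $e=e_1$ which is supported on $\Q e_2$. It has the shape \eqref{seed}. The constant term of $\Eis(\omega)$ is the sum of $\omega$ and an intertwined term. The latter has a different homogeneity under the centre of $\GL(I)(\R)$, so it vanishes. Now the constant term map is defined over $\Qb$, and its kernel consists of cusp forms. By Lemma \ref{separation} it is injective on the $\mm$-part. The claim follows.
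\end{proof}

We will integrate Eisenstein series over subgroups $J\subset\SO(W)$ of two kinds:
\begin{itemize}
\item[(I)] $J=U\rtimes\SO(V')$, where $V'$ is the orthogonal complement in $W_1$ of an anisotropic vector $T$;
\item[(II)] $J=\SO(V')$, where $V'$ is the orthogonal complement in $W$ of an anisotropic vector.
\end{itemize}
A representation $\Pi$ of $\SO(V')$ is viewed as one of $J$, with $u(x)$ acting by $\psi(-(T,x))$ in case (I). In both cases $J$ has an open orbit on the isotropic planes, and we suppose that $I$ lies in it. Let $J_0$ be the subgroup of $J\cap P$ which acts unipotently on $I$. We put
\[
D^S(s,\sigma):=L^S(s+\tfrac12,\sigma\times h)\,L^S(2s,\tau,\varrho_d),
\]
with local factors $D_p$. The following is the unramified computation of Ginzburg, Piatetski-Shapiro and Rallis \cite{GPSR}; see also \cite{JZ1} and \cite[Section 4]{JZ2}.

\begin{theorem}\label{unram}
Suppose that all the data are unramified at $p$. Let $b_p$ be the $\sigma_p$-valued function obtained by applying the Whittaker functional to a spherical vector in the induction of $\tau_p|\det|^{s-1/2}\otimes\sigma_p$. Let $v_p\in\Pi_p$ be spherical. Let $\beta$ be a Bessel functional, that is, a bilinear form on $\sigma_p\times\Pi_p$ with the $J_0$-equivariance which makes the integrand below well defined. Then, for $\mathrm{Re}(s)$ large and the unramified measures,
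\[
\int_{J_0(\Q_p)\backslash J(\Q_p)}\beta\left(b_p(g),\Pi_p(g)v_p\right)dg=\frac{L_p(s,\Pi\times h)}{D_p(s,\sigma)}\,\beta(b_p(1),v_p).
\]
\end{theorem}

At the primes of $S$ we make the following choice. Let $\phi\in\sigma$ have algebraic values and be unramified outside $S$. Let $O$ be a small open subgroup of $\prod_{p\in S}\mathbb Z_p^\times$. Its characteristic function $\mathbf 1_O$ lies in the Kirillov model of $\tau_S$. Recall also that $PJ$ is open. So for any small enough open compact subgroup $K_S$ of $J(\Q_S)$, there is a section which is spherical outside $S$, is $K_S$-invariant and supported on $P(\Q_S)K_S$ at $S$, and satisfies
\[
b\left(\mathrm{diag}(t,1)\times g_0\right)=\mathbf 1_O(t)\,\phi(g_0)\qquad\left(t\in\Q_S^\times,\ g_0\in\SO(W_0)(\A_f)\right).
\]
It is arithmetic, because the Whittaker model of $\tau_f$ is defined over $\Qb$. We call it a \emph{test section} for $\phi$.

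\begin{remark}\label{hecke}
The unfoldings below are to be read as follows. We multiply the section by the extension of $|\det|^{s-m}$ given by the Iwasawa decomposition. For $\mathrm{Re}(s)$ large, everything converges absolutely. The integrals at $S$ do not depend on $s$, and the archimedean ones converge absolutely for $\mathrm{Re}(s)>m-\frac12$. The resulting identity therefore continues to $s=m$, and we write it only there.
\end{remark}

\section{The Normalising Factor}

Our aim in this Section is to evaluate $D^S(m,\sigma)$. Results of the type (b) below, and the induction which proves them, are due to Furusawa and Morimoto \cite{FM}. We give a proof, since we need every weight and every point allowed by \eqref{cond}.

\begin{proposition}\label{definite}
Let $d\geq3$, let $A,B$ satisfy \eqref{cond}, and put $\Omega=\left(\pi^{2m}Q(h)\right)^{\lfloor(d-1)/2\rfloor}$. Let $\sigma$ and $\Pi$ be automorphic representations of the groups of positive definite spaces of dimensions $d-2$ and $d-1$. Assume that the entries of their weights are at most $B$ in absolute value. Then the functions below are holomorphic at $m$, and
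\[
\text{\emph{(a)}}\quad D^S(m,\sigma)\in\Qb\,\pi^{2m+\lfloor(d-2)/2\rfloor}\,\Omega,\qquad\qquad\text{\emph{(b)}}\quad L^S(m,\Pi\times h)\in\Qb\,\Omega .
\]
\end{proposition}
\begin{proof}
Statement (a) for $(d,A,B)$ follows from \eqref{sturm} with $c=2m$ and from (b) for $(d-1,A+1,B)$. When $d=3$, only \eqref{sturm} is needed, since $L^S(s,\sigma\times h)=1$. By induction, it remains to deduce (b) from (a) for the same triple.

Let $V'$ be the space of $\Pi$ and $\mu'$ its weight. Choose $\varphi\in\Pi$ with algebraic values and $\varphi(1)\neq0$. After rescaling $q$, there is $v\in V'$ with $q(v)=\frac12$. Put $W_0=v^\perp$. By decomposing the restriction of $\varphi$ to $\SO(W_0)$, we find $E_\mu\subset E_{\mu'}$, a representation $\sigma$ of weight $\mu$, and $\phi\in\sigma$ with algebraic values, such that
\[
\mathcal P:=\int_{\SO(W_0)(\Q)\backslash\SO(W_0)(\A_f)}\langle\phi(g_0),\varphi(g_0)\rangle\,dg_0\in\Qb^\times .
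\]
Let $W_1=V'\oplus\Q T$ with $q(T)=-\frac12$, and $W=\Q e\oplus W_1\oplus\Q f$. The vectors $\theta=v+T$ and $\theta'=(v-T)/2$ form a hyperbolic pair. We apply Section \ref{eissec} in case (I), with $(e_1,e_2)=(\theta,f)$, to a test section $\omega$ for $\phi$. By the branching law there is a projection $\pr:E^f_\Lambda\to E_{\mu'}$ over $\Qb$. Let $a(T,g)$ be the Fourier coefficient of $\Eis(\omega)$. By Proposition \ref{eismot},
\[
\mathcal B:=\int_{\SO(V')(\Q)\backslash\SO(V')(\A_f)}\langle\pr a(T,g),\varphi(g)\rangle\,dg\in\Qb .
\]

We now unfold. A rational isotropic plane in $e^\perp$ contains $e$, and contributes only to coefficients of isotropic index. The other planes form a single $J(\Q)$-orbit by Witt's theorem, and $J\cap P=J_0=u(\mathbb G_a\theta)\times\SO(W_0)$. Write $z=w\theta+\zeta+\alpha\theta'$ with $\zeta\in W_{0,\C}$. Then
\[
(Z,e_1)=\alpha,\qquad\frac{(Z,e_2)}{(Z,e_1)}=-w-\frac{q(\zeta)}\alpha,\qquad(T,z)=-w+\frac\alpha2 .
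\]
So the integral over $w$ selects the term $c=1$ of \eqref{seed}. Let $u_1$ be the analogue of $u$ for the pair $\theta,\theta'$ in $W_1$. A direct computation gives $u(-z)\epsilon\equiv-\alpha^2u_1(\zeta/\alpha)\theta'$ modulo $\C f$. Hence
\[
Z^{A-B}\cdot b=\alpha^{2B}\,u(z)\,u_1(\zeta/\alpha)\,b,
\]
where we identify $E_\mu$ with the subspace of $E_\Lambda^f$ fixed by the unipotent radical of the stabiliser of $\Q\theta'$. The archimedean factor of $\mathcal B$ is thus given by
\[
\mathcal C(b)=\int_{\mathrm{Im}\,\alpha=1}\int_{W_0(\R)}\e\!\left(-\frac{q(\zeta)}\alpha-\frac\alpha2\right)\alpha^{2B-\ell}\,\pr\left(u_1(\zeta/\alpha)b\right)d\zeta\,d\alpha .
\]
The inner integrand is a Gaussian times a polynomial, so we may substitute $\zeta=i\alpha\eta$ and rotate the contour to real $\eta$. The integral over $\alpha$ becomes $\int\e(-\alpha x)\alpha^{-2m}d\alpha$ with $x=\frac12-q(\eta)$. It equals $(-2\pi i)^{2m}x^{2m-1}/(2m-1)!$ if $x>0$, and vanishes otherwise. So, up to a factor in $\Qb^\times$,
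\[
\mathcal C(b)=\pi^{2m}\int_{2q(\eta)<1}(1-2q(\eta))^{2m-1}\,\pr\left(u_1(i\eta)b\right)d\eta .
\]
By multiplicity one, $\mathcal C(b)=c_\infty\pr(b)$ for a scalar $c_\infty$. We are integrating a polynomial with algebraic coefficients over a ball of dimension $d-2$, so $c_\infty\in\Qb\,\pi^{2m+\lfloor(d-2)/2\rfloor}$.

We claim that $\mathcal C\neq0$. The group $\SO(V')(\R)$ is transitive on the real isotropic lines of $W_1$, so the translates of $E_\mu$ span $E^f_\Lambda$. Hence $\pr$ is injective on $E_\mu$. Next, $u_1(i\eta)$ lies in the group of the real space spanned by $T,v,i\eta$, and
\[
(T,u_1(i\eta)\theta')=(1-2q(\eta))\,(T,\theta').
\]
So $u_1(i\eta)\theta'=(1-2q(\eta))g_\eta\theta'$ for a hyperbolic rotation $g_\eta$ of the plane spanned by $v$ and $i\eta$. By continuity in $\eta$, it lies in the identity component. The element $g_\eta^{-1}u_1(i\eta)$ scales $\theta'$ and acts trivially on $\theta'^\perp/\theta'$. Therefore
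\[
u_1(i\eta)b=(1-2q(\eta))^B\,g_\eta b .
\]
Now $g_\eta\in\exp(i\,\mathfrak{so}(V')_\R)$ acts on $E_{\mu'}$ as a positive definite operator. So the last integrand has positive inner product with $\pr(b)$ for $b\neq0$, and the claim follows.

The integral at $S$ is a rational volume, by the choice of $\omega$. Theorem \ref{unram} then gives
\[
\mathcal B\sim\pi^{2m+\lfloor(d-2)/2\rfloor}\;\mathcal P\;\frac{L^S(m,\Pi\times h)}{D^S(m,\sigma)} .
\]
In view of Remark \ref{hecke}, this shows that (a) implies (b).
\end{proof}

\section{Integral Representation of the Regulator}

We return to the data $V,G,M,j$ of Subsection \ref{regsec}. We put $d=n+1$ and assume that the integers $A,B$ of \eqref{AB} satisfy \eqref{cond}. Note that $j=d+A$.

\subsection{Construction of the extension}
Write $V=\Q e\oplus V_1\oplus\Q f$, and let $a(T,g)$ now denote the Fourier coefficients of $G$. Translation by $\SO(V)(\A_f)$ and change of level give motivic isomorphisms on $M$, and multiply inner products by rational numbers. So we may assume that $a(T,1)\neq0$ for some $T$, and we may shrink the level freely.

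Since $q(T)<0$, the space $W_0=T^\perp\subset V_1$ is positive definite. The function $g_0\mapsto a(T,g_0)$ is a non-zero form on $\SO(W_0)$ with values in $E^f_\nu$. Hence there are $E_\mu\subset E^f_\nu$, a representation $\sigma$ of weight $\mu$, and $\phi\in\sigma$ with algebraic values, such that
\begin{equation}\label{bessel}
\int_{\SO(W_0)(\Q)\backslash\SO(W_0)(\A_f)}\langle\phi(g_0),\pr_\mu a(T,g_0)\rangle_\mu\,dg_0\in\Qb^\times .
\end{equation}
Here $\pr_\mu$ is the projection to $E_\mu$, and $\langle\ ,\ \rangle_\mu$ is the definite Hermitian form on $E_\mu$.

Let $W=V\oplus\Q v$ with $q(v)=-q(T)$, and put $\theta=T+v$. We apply Section \ref{eissec} in case (II), with $(e_1,e_2)=(e,\theta)$ and $\Lambda=(A,B,\mu)$. Let $\omega$ be a test section for $\phi$. We have
\[
A\geq\nu_1\geq B\geq\nu_2\geq\mu_1\geq\cdots,
\]
so there is a non-zero $\SO(V)$-map $\br:E_\Lambda\to E_\nu$ over $\Qb$. Let $\iota^*$ denote pull-back along $X\to Y$ followed by $\br$. Its cone gives an exact sequence of motives
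\begin{equation}\label{cone}
H^n(Y,E_\Lambda)\xrightarrow{\iota^*}H^n(X,E_\nu)\longrightarrow H^d(Y,X)\longrightarrow H^d(Y,E_\Lambda)\xrightarrow{\iota^*}H^d(X,E_\nu).
\end{equation}
By Propositions \ref{eismot} and \ref{facts}(b), there is a morphism $M'\to H^d(Y,E_\Lambda)$ which sends $\gamma$ to $\Eis(\omega)$.

\begin{lemma}
The composites $M'\to H^d(X,E_\nu)$ and $\pr_M\circ\,\iota^*:H^n(Y,E_\Lambda)\to M$ are zero.
\end{lemma}
\begin{proof}
We use Proposition \ref{facts}(a). Since $j>k$, we have $F^jH^d(X,E_\nu)=0$. So the first map is not injective, and it vanishes because $M'$ is simple. If the second were non-zero, it would be surjective, and the Hodge type $(d-1+\nu_1,-\nu_1)$ of $G$ would occur in $H^n(Y,E_\Lambda)$. The first index forces $\nu_1=B$, and the second forces $\nu_1=A$. But $A>B$.
\end{proof}

We may therefore pull back \eqref{cone} to $M'$ and push it out along $\pr_M$. This gives an extension
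\[
0\longrightarrow M\longrightarrow\cX_\omega\longrightarrow M'\longrightarrow0 .
\]

\subsection{A primitive of the Eisenstein form}
In the coordinates $Z=u(z)f$ on $\mathcal D_W$ we have $(Z,e_1)=1$, $(Z,e_2)=(\theta,z)$ and $\epsilon=u(z)\theta$. Replacing $z$ by $z+w\theta$ replaces $Z$ by $Z+w\epsilon$, and changes neither $\epsilon$ nor $(\theta,z)$. So if we write $\omega=\omega^\flat(z)\,dz$, then $\omega^\flat(z+w\theta)$ is a polynomial in $w$. We put
\[
t:=\frac{q(y)}{(\theta,y)},\qquad Z^*:=Z-2it\epsilon .
\]
Then $(Z^*,\overline Z)=4q(y-t\theta)=0$ and $(Z^*,Z)=0$, so $Z^*$ has Hodge type $(0,0)$ at the point $Z$. Consequently
\begin{equation}\label{type}
Z^{p-B}(Z^*)^{A-p}\cdot b\quad\text{has Hodge type }(p,-p)\qquad(B\leq p\leq A,\ b\in E_\mu).
\end{equation}

\begin{defn}
With $i_\theta$ denoting contraction by $\theta$, we define the $(n,0)$-form
\[
\xi:=\left(\int_{-2it}^0\omega^\flat(z+w\theta)\,dw\right)i_\theta dz .
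\]
\end{defn}

By Euler's beta integral, $\xi$ is obtained from \eqref{seed} on replacing $Z^{A-B}\cdot b\ dz$ by
\begin{equation}\label{xi}
\frac{2it}{A-B+1}\sum_{p=B}^{A}Z^{p-B}(Z^*)^{A-p}\cdot b\ \,i_\theta dz .
\end{equation}
The lines $z+\C\theta$ are the orbits of the centre of $N(\C)$, and $Z^*$ is the only point in the orbit of $Z$ which is orthogonal to $\overline Z$. So $\xi$ is the image of $\omega$ under a $P(\R)$-equivariant map of smooth bundles. Since $P(\R)$ is transitive on $\mathcal D_W$, the coordinates of $\xi$ lie in the same induced representation as those of $\omega$. Thus $\Eis(\xi)$ is defined, and its derivatives have moderate growth.

\begin{proposition}\label{regint}
We have $\Reg(\cX_\omega)=\pm(2\pi i)^{-n}\langle\iota^*\Eis(\xi),G\rangle$.
\end{proposition}
\begin{proof}
Let $\partial_\theta$ be the holomorphic derivative in the direction $\theta$, and put $z^*=z-2it\theta$. Since $\partial_\theta t=1/2i$, we have
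\[
\partial\xi=\left(\omega^\flat(z)-\omega^\flat(z^*)+2i(\partial_\theta t)\,\omega^\flat(z^*)\right)dz=\omega,\qquad\overline\partial\xi=2i\,\omega^\flat(z^*)\,\overline\partial t\wedge i_\theta dz .
\]
By \eqref{type}, $\omega^\flat(z^*)$ has type $(B,-B)$. Therefore the closed form
\[
\mathcal E':=\Eis(\omega)-d\Eis(\xi)=-\Eis(\overline\partial\xi)
\]
lies in $\Fb^{1-B}$. We have $\iota^*\Eis(\omega)=0$, since $X$ has dimension $d-1$. So $\iota^*\mathcal E'$ is exact. By strictness, it equals $d\beta$ for an $n$-form $\beta\in\Fb^{1-B}$ of moderate growth.

By Proposition \ref{facts}(c), the filtered space $H^d(Y,X)$ is computed by pairs of forms on $Y$ and $X$, with differential $(\alpha,\alpha')\mapsto(d\alpha,\iota^*\alpha-d\alpha')$. We may take $\gamma_1=(\Eis(\omega),0)$ and $\gamma_2=(\mathcal E',\beta)$. Their difference $(d\Eis(\xi),-\beta)$ is cohomologous to $(0,-\beta-\iota^*\Eis(\xi))$. Finally $\langle\beta,G\rangle=0$, because $G$ has total type $(k,-\nu_1)$ and $-\nu_1<1-B$.
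\end{proof}

\subsection{Calculation of the integral}
The next Lemma is the source of the non-vanishing at infinity. In it, we use the notation $p\cdot b$ at the point $Z=f$, where $\Sigma_f=\C f\oplus\C\theta$.

\begin{lemma}\label{kappa}
The map $\kappa(b):=\br\left(f^{\nu_1-B}\theta^{A-\nu_1}\cdot b\right)$ is an $\SO(W_0)$-equivariant injection of $E_\mu$ into $E^f_\nu$.
\end{lemma}
\begin{proof}
The $\SO(V)(\C)$-orbit of $\Sigma_f$ consists of all isotropic planes not contained in $V_\C$, and is dense. So the translates of $E(\Sigma_f)$ span $E_\Lambda$, and $\br$ does not vanish on $E(\Sigma_f)$. Let $p$ be the largest integer with $\br(f^{p-B}\theta^{A-p}\cdot E_\mu)\neq0$.

The unipotent radical of the stabiliser of $\C f$ in $\SO(V)$ fixes $f$, adds multiples of $f$ to $\theta$, and acts trivially on $\Sigma_f^\perp/\Sigma_f$. By the maximality of $p$, it fixes this image, which therefore lies in $E^f_\nu$. The torus which scales $f$ and inversely scales $e$ has weight $p$ on the image and weight $\nu_1$ on $E^f_\nu$. Hence $p=\nu_1$. As $E_\mu$ is irreducible, $\kappa$ is injective.
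\end{proof}

\begin{proposition}\label{zeta}
We have
\[
\langle\iota^*\Eis(\xi),G\rangle\sim\pi^{n+\lfloor(n-1)/2\rfloor}\,\frac{L^S(m,G\times h)}{D^S(m,\sigma)} .
\]
\end{proposition}
\begin{proof}
The isotropic planes contained in $V$ do not contribute, because of the support of $\omega$ at $S$. Any other rational isotropic plane is spanned by an isotropic vector $e'\in V$ and a vector $T'+v$, with $T'\in V$ orthogonal to $e'$ and $q(T')=q(T)$. By Witt's theorem, these planes form one orbit under $\SO(V)(\Q)$. The stabiliser of $I$ is $\GL_1\ltimes J_0$. Here $\GL_1$ scales $e$, and $J_0=\SO(W_0)\ltimes u(V_1)$.

We unfold the Eisenstein series. The group $\GL_1(\Q)$ permutes the terms $c\in\Q^\times$ of $\xi$ simply transitively, so a second unfolding leaves only the term $c=1$. On $\mathcal D_V$ we have $(\theta,z)=(T,z)$. The integral over $u(V_1)$ therefore selects the coefficient $a(T,g)$ of $G$.

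By \eqref{type}, only the term $p=\nu_1$ of \eqref{xi} pairs with $G$. We expand $(Z^*)^{A-\nu_1}=(Z-2it\epsilon)^{A-\nu_1}$. Every monomial which contains $Z$ gives a vector in $F^{\nu_1+1}$, and this is killed by $\br$. Thus, on $\mathcal D_V$,
\[
\br\left(Z^{\nu_1-B}(Z^*)^{A-\nu_1}\cdot b\right)=(-2it)^{A-\nu_1}\,u(z)\,\kappa(b).
\]
We obtain
\begin{equation}\label{unfolded}
\langle\iota^*\Eis(\xi),G\rangle\sim\pi^{j+k}\int_{\SO(W_0)(\Q)\,u(V_1(\A_f))\backslash\SO(V)(\A_f)}\mathcal J\left(b(g),a(T,g)\right)dg,
\end{equation}
where
\[
\mathcal J(b,a)=\int_{q(y)<0,\ (T,y)>0}|t|^{A-\nu_1+1}\,e^{-4\pi(T,y)}\,\langle u(iy)\kappa(b),u(iy)a\rangle\,dy,
\]
and $y$ runs over $V_1(\R)$.

For $a=\kappa(b)\neq0$, the inner product in $\mathcal J$ is, up to a fixed sign, the square of the Hodge norm of a non-zero vector. So $\mathcal J\neq0$ by Lemma \ref{kappa}. In general this inner product equals $\langle u(2iy)\kappa(b),a\rangle$. Since $a$ pairs only with vectors of weight $-\nu_1$ for $\GL_1$, it is a homogeneous polynomial of degree $2\nu_1$ in $y$. Its coefficients are algebraic if $a$ and $b$ are.

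We slice the cone by $y_0=(T,y)$. The radial integral is
\[
\int_0^\infty y_0^{A+\nu_1+n}e^{-4\pi y_0}\,dy_0\sim\pi^{-(A+\nu_1+n+1)}=\pi^{n-j-k}.
\]
The slice $y_0=1$ is a ball of dimension $n-1$, on which the integrand is a polynomial. It contributes an algebraic multiple of $\pi^{\lfloor(n-1)/2\rfloor}$. As $\mathcal J$ is invariant under $\SO(W_0)(\R)$, multiplicity one gives
\[
\pi^{j+k}\mathcal J(b,a)=c_0\,\pi^{n+\lfloor(n-1)/2\rfloor}\,\langle b,\pr_\mu a\rangle_\mu,\qquad c_0\in\Qb^\times .
\]

In \eqref{unfolded} we now integrate first over $\SO(W_0)$. At each $p\notin S$ this produces a Bessel functional on $\sigma_p$ and the representation generated by $\overline G$. The latter has the same standard $L$-factor as $G$. By Theorem \ref{unram}, these primes contribute $L^S(m,G\times h)/D^S(m,\sigma)$. We choose $O$ and $K_S$ so small that they fix $G$. What remains is then a positive rational multiple of the period \eqref{bessel}, and the Proposition follows.
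\end{proof}

\section{Beilinson's Formula}

We can now state the main Theorem.

\begin{theorem}\label{main}
Let $V$ be a rational quadratic space of signature $(n,2)$ with $n\geq3$, and put $r=\lfloor n/2\rfloor+1$. Let $G$ be a holomorphic cuspidal eigenform on $\SO(V)$, of weight $\nu$ and any level, which is not CAP. Let $M$ be as in Subsection \ref{regsec}, and put $k=n+\nu_1$. Let $h$ be a newform of weight $\ell$, of any level and character. Let $j$ be an integer with
\[
\max(k+1,\ \ell+n-k)\leq j\leq\ell-\nu_2,
\]
and put $m=j-(n+\ell-1)/2$. Assume either that $m\geq n/2+1$, or that $m>1$ and \emph{(WT)} holds. Then $L^S(s,G\times h)$ is holomorphic at $m$, and there is an extension of motives over $\Q$
\[
0\longrightarrow M\longrightarrow\cX\longrightarrow M(h)^\vee(-j)\longrightarrow0
\]
such that
\[
L^S(m,G\times h)=\pi^{2mr}\,Q(h)^{r-1}\,\Reg(\cX).
\]
If $m>n/2+1$, or if $G$ is tempered outside $S$, then this value is non-zero, and $\cX$ does not split even as a mixed Hodge structure.
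\end{theorem}
\begin{proof}
The assumptions say that the integers $A,B$ of \eqref{AB} satisfy \eqref{cond} with $d=n+1$. Proposition \ref{definite}(a) gives
\[
D^S(m,\sigma)\in\Qb\,\pi^{\lfloor(n-1)/2\rfloor}\,\pi^{2mr}Q(h)^{r-1}.
\]
We combine this with Propositions \ref{regint} and \ref{zeta} and Remark \ref{hecke}. They show that $L^S(s,G\times h)$ is holomorphic at $m$, with value $c\,\pi^{2mr}Q(h)^{r-1}\Reg(\cX_\omega)$ for some $c\in\Qb$. We take $\cX=c\,\cX_\omega$ in the $\Qb$-space $\mathrm{Ext}^1(M',M)$.

In the two cases of the last assertion the Euler product converges absolutely at $m$, in the first case by \eqref{bound}. So the value is non-zero. The regulator depends only on the mixed Hodge structure of $\cX$, and vanishes if that splits.
\end{proof}

\begin{corollary}\label{beil}
In the situation of Theorem \ref{main}, suppose that $M$ is a motive for $G$. Then Beilinson's conjecture, in the form \eqref{conj}, holds for $M\otimes M(h)(j)$.
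\end{corollary}
\begin{proof}
This follows from Theorem \ref{main} and Proposition \ref{prediction}.
\end{proof}

The next Corollary makes no assumption on the realisations of $M$. It is a case of the conjecture on special values discussed by Kontsevich and Zagier in \cite{KZ}.

\begin{corollary}\label{periods}
In the situation of Theorem \ref{main}, the number $L^S(m,G\times h)$ lies in the ring generated by $1/\pi$ and the Kontsevich--Zagier periods.
\end{corollary}
\begin{proof}
This ring contains the periods of all motives \cite{HM}, and so the entries of $F_\infty$ in any de Rham basis. In particular it contains $Q(h)$, by \eqref{Qh}. We may take $\gamma_1\in F^j\cX_{\dR}$ and $\gamma_2=F_\infty\,\varsigma(F_\infty\gamma)$, where $\varsigma$ is a $\Qb$-linear section of $F^{1-B}\cX_{\dR}\to M'_{\dR}$. The de Rham coordinates of $F_\infty(\gamma_1-\gamma_2)$ then lie in the ring. Finally, $\Reg(\cX)$ is the value on this vector of the de Rham rational functional $y\mapsto(2\pi i)^{-n}\langle F_\infty y,G\rangle$.
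\end{proof}

We end with the $L$-function of \cite{BP}. Let $V$ be the sum of two hyperbolic planes and the norm form of $\Q(i)$. Then $\mathrm{PGU}(2,2)\cong\mathrm{PGSO}(V)$. A Hermitian cuspidal eigenform of degree two and weight $k\equiv0\pmod4$ therefore pulls back to an eigenform of weight $(k-4,0,0)$ on $\SO(V)$. Its standard $L$-function is the exterior square $L$-function of degree six. Taking $n=4$ and $r=3$, we obtain the following.

\begin{corollary}\label{herm}
Let $G$ be such a Hermitian eigenform, not CAP, and let $h$ be a newform of weight $\ell>k$. Let $j$ be an integer with $\max(k+1,\ell-k+4)\leq j\leq\ell$ and $2j\geq\ell+9$. Then there is an extension $\cX$ of $M(h)^\vee(-j)$ by $M$ such that the degree $12$ $L$-function satisfies
\[
L^S\!\left(j-\frac{\ell+3}2,\ G\times h\right)=\pi^{6j-\ell-11}\,\langle h,h\rangle^2\,\Reg(\cX).
\]
In particular, this value is a period divided by a power of $\pi$. Under \emph{(WT)}, the condition $2j\geq\ell+9$ may be replaced by $2j\geq\ell+6$.
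\end{corollary}

\end{document}
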